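\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\wh}{\widehat}
\newcommand{\E}{{\cal E}}
\newcommand{\Ai}{\mathop{\rm Ai}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\fp}{\mathop{\rm f.p.}\nolimits}

\begin{document}
\title{Airy function for ${\cal N}=2$ theories\\on squashed three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Airy conjecture for the squashed sphere partition function of
3d ${\cal N}=2$ $U(N)$ gauge theories with three adjoint chiral multiplets
and fundamental flavors. This class contains the ADHM and $V^{5,2}$ theories.
For every value of the squashing parameter and for general R charges,
the partition function is an Airy function of $N$ up to a relative error
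exponentially small in $\sqrt N$. The argument of the Airy function is
obtained in closed form, and the $N$-independent prefactor is determined in part.
The proof does not require the matrix model to be a free Fermi gas.
The Airy differential equation arises as a loop equation.
\end{abstract}

\tableofcontents

\section{Introduction}
Localization reduces the ${\bf S}^3$ partition function of a 3d ${\cal N}=2$
gauge theory to a matrix integral\cite{KWY,Jafferis,HHL1}.
For the theory on $N$ M2-branes, the large $N$ expansion of this integral
is a prediction for quantum M-theory in AdS$_4$, and squashing the sphere
gives this prediction a continuous parameter $b$.
The same integral appears on the ellipsoid\cite{HHL2}, where $b>0$,
and on the $SU(2)\times U(1)$ symmetric sphere of Imamura and Yokoyama\cite{IY},
where $|b|=1$ and $\re b>0$. We treat both cases together and write
\begin{equation}
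Q=b+\frac1b=\frac2v,\quad 0<v<\infty .
\end{equation}

It was shown in \cite{IY} that for a large class of non-chiral quiver gauge
theories the free energy $F=-\log Z$ satisfies
\begin{equation}
F_{\rm squashed}=\frac1{v^2}F_{\rm round}
\label{leading}
\end{equation}
at the leading order $N^{3/2}$. (See \cite{MPS} for the ellipsoid and its gravity dual.)
A much stronger statement is now expected.
The Airy conjecture\cite{Hristov,BHR1,BHR2,Tale} asserts that
\begin{equation}
Z(N)=e^AC^{-1/3}\Ai\!\left[C^{-1/3}(N-B)\right]
\left(1+{\cal O}(e^{-\gamma\sqrt N})\right),
\label{airy}
\end{equation}
where $A$, $B$, $C$ and $\gamma>0$ do not depend on $N$.

The form (\ref{airy}) was found for the ABJM theory\cite{ABJM} on the round
sphere in \cite{FHM,MP}. The method of \cite{MP} rewrites the matrix integral
as a free Fermi gas. It has been applied to other theories and R charges on the
round sphere\cite{MezeiPufu,GM,Nosaka,HKP}, to $b^2=3$\cite{Hatsuda},
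and to loci on which a mass is tuned to the squashing\cite{CKS,KNP}.
All these derivations need special parameters at which the double sine
functions simplify. For generic parameters, (\ref{airy}) is supported by numerical
and planar computations\cite{GH,Tale}; a recent summary is given in \cite{Hong}.
On the gravity side, $B$ and $C$ have been obtained by equivariant localization,
under a conjecture on the higher derivative terms of M-theory\cite{BGGPS1},
and a formula for $A$ has been proposed\cite{BGGPS2}.
To our knowledge, (\ref{airy}) has not been derived in field theory for
generic squashing and R charges in any M2-brane theory.

The purpose of this paper is to give such a derivation.
We consider $U(N)$ gauge theories without Chern-Simons term which contain
three adjoint chiral multiplets with R charges $\Delta_I>0$, $\sum_I\Delta_I=2$,
and any number of flavors. The flavor $f$ is a fundamental and an
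anti-fundamental chiral multiplet with a common R charge $0<\Delta_f<2$
and a real vector-like mass $m_f$. We define
\begin{equation}
a_I=\frac{\Delta_I}{v},\quad \nu_f=\frac{1-\Delta_f}{v},\quad \nu=\sum_f\nu_f .
\end{equation}
A real parameter $\zeta$ (an imaginary FI parameter) mixes the R-symmetry with
the topological symmetry. We assume $|\zeta|<\nu$, which makes the integral converge,
and fix the origin of the vector multiplet scalar by $\sum_f\nu_fm_f=0$.
For all these theories and all $v$ we prove (\ref{airy}) with
\begin{align}
C&=\frac{\nu}{4\pi^2a_1a_2a_3(\nu^2-\zeta^2)},\nonumber\\
B&=\frac{8\sum_f\nu_f(\nu_f^2-3m_f^2)-\nu\left(b^2+b^{-2}+\sum_Ia_I^2\right)}{24a_1a_2a_3}
+\frac{\nu\left(\sum_Ia_I^{-1}-Q\right)}{12(\nu^2-\zeta^2)} .
\label{BC}
\end{align}
This extends (\ref{leading}) to all orders in $1/N$ for this class.
The class includes the ADHM theory, which for one flavor is dual to the
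ABJM theory at level one, and the theory dual to the non-toric
background AdS$_4\times V^{5,2}/{\bf Z}_{N_f}$\cite{Jafferis2}.

To see why no free fermions are needed, let us regard the eigenvalues as a gas
with a short-range interaction in an asymptotically linear potential.
Near the origin its density is of order $\sqrt N$, and we will show that
the fluctuations there are Gaussian with exponential accuracy, except for one
mode, the chemical potential. The two ends of the gas are strongly coupled,
but we do not have to solve them. Because the force on them is constant,
a virial identity expresses $N$ by correlation functions near the origin.
This identity becomes the Airy equation for the remaining mode.

Several ingredients are known from other contexts.
${\cal N}=2$ matrix models were treated as interacting Fermi gases in \cite{MP2}.
The derivation of Gaussian fluctuations from loop equations and an a priori
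bound follows the strategy of \cite{Johansson}, and loop equations with finite
shifts, due to Nekrasov, were used for discrete ensembles in \cite{BGG}.
The exponential accuracy is suggested by the strong Szeg\H{o} theorem for analytic
symbols\cite{BO} and by bosonization\cite{Haldane}.

We proceed in the following order.
Section \ref{model.sec} rewrites the partition function as a gas,
and states a general formula which contains (\ref{BC}).
The formula is proved in Sections \ref{loop.sec} and \ref{step.sec},
with one estimate postponed to Appendix \ref{bound.sec}.
Its consequences are worked out in Section \ref{largen.sec},
and Section \ref{conc.sec} lists what remains open.

We use the following notation.
The Fourier transform is $\wh f(t)=\int f(x)e^{-itx}dx$,
the pairing $(f,g)=\int fg\,dx$ is bilinear, and $x_+=\max(x,0)$.
The space $\E_\alpha$ consists of functions holomorphic in $|\im z|<\alpha$ with
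\begin{equation}
\|f\|_\alpha=\sup e^{\alpha|\re z|}|f(z)|<\infty,
\end{equation}
and $\E=\bigcup_{\alpha>0}\E_\alpha$.
A shift of the contour shows that the Fourier transform maps each $\E_\alpha$
boundedly into some $\E_{\alpha'}$. The same holds for differentiation,
for the decaying primitive of a function with zero integral,
and for Fourier multipliers which are holomorphic and polynomially bounded in a strip.
$M$ and $\gamma$ denote positive constants which are independent of $N$
and may change from line to line. $N$ is always assumed to be large enough.

\section{Matrix model on the squashed sphere}\label{model.sec}
\subsection{Partition function}
Let $s_b$ be the double sine function in the convention of \cite{IY}.
We use the combination $D_y(x)=s_b(iy+x)s_b(iy-x)$, which has the
standard representation
\begin{equation}
\log D_y(x)=\int_0^\infty\frac{dt}{t}
\left[\frac{\sinh yt\,\cos xt}{S(t)}-\frac{4y}{t}\right],\quad
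S(t)=\sinh\frac{bt}2\sinh\frac{t}{2b},
\label{Dint}
\end{equation}
for real $x$ and $|y|<Q/2$. For $x\neq0$ this also holds at $y=Q/2$, where
$1/D_{Q/2}(x)=4\sinh(\pi bx)\sinh(\pi x/b)$.
Note that $S(t)>0$ for real $t\ne0$ for both kinds of squashing.
With the usual normalization of the measure, the partition function is\cite{HHL2,IY}
\begin{equation}
Z(N)=\frac1{N!}\int d^Nx\,
\frac{\prod_I\prod_{i,j}s_b(\frac{iQ}2-ia_I-x_{ij})}{\prod_{i<j}D_{Q/2}(x_{ij})}
\prod_i\Big[e^{-2\pi\zeta x_i}\prod_fD_{\nu_f}(x_i-m_f)\Big],
\label{Zdef}
\end{equation}
where $x_{ij}=x_i-x_j$. In the notation of \cite{IY}, the $x_i$ are the eigenvalues
of $r\sigma_0/v$.

\subsection{Potentials}
The integrand of (\ref{Zdef}) is non-negative. Its one-body potential is
\begin{equation}
U(x)=2\pi\zeta x-\sum_f\log D_{\nu_f}(x-m_f).
\label{Udef}
\end{equation}
The two-body potential is $V=\log D_{Q/2}-\sum_I\log D_{Q/2-a_I}$.
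Since $\sum_Ia_I=Q$, the subtraction terms in (\ref{Dint}) cancel, and we have the identity
$\sinh\frac{Qt}2-\sum_I\sinh(\frac Q2-a_I)t=4\prod_I\sinh\frac{a_It}2$.
Therefore
\begin{equation}
\wh V(t)=\frac{2\pi K(t)}{t},
\label{Vhat}
\end{equation}
with
\begin{equation}
K(t)=\frac{2\prod_I\sinh\frac{a_It}2}{S(t)}
=\frac{\prod_I(1-e^{-a_It})}{(1-e^{-bt})(1-e^{-t/b})}.
\label{Kdef}
\end{equation}
Our proof uses only the following two properties.
\begin{itemize}
\item[(A)] $K$ is odd, $K(t)-\tanh t\in\E$, and $K(t)/t>0$ for all real $t$, including $t=0$.
\item[(B)] $U$ is real, and there are $c_\pm>0$ such that
\[
U(x)-\frac{c_++c_-}2\log(2\cosh x)-\frac{c_+-c_-}2x\in\E .
\]
In particular, $U$ approaches $U_0(x)=c_+x_++c_-(-x)_+$ exponentially.
\end{itemize}
The function (\ref{Kdef}) clearly satisfies (A).
By (\ref{Dint}), the Fourier transform of $\log D_y(x)+2y\log(2\cosh\pi x)$ is in $\E$.
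Together with $\sum_f\nu_fm_f=0$, this shows that (\ref{Udef}) satisfies (B) with
\begin{equation}
c_\pm=2\pi(\nu\pm\zeta).
\end{equation}

For $K=\tanh\delta t$, the potential defined by (\ref{Vhat}) is
\begin{equation}
V_\delta(x)=-\log\tanh^2\frac{\pi x}{4\delta}.
\label{Vdelta}
\end{equation}
By (A), $V-V_\delta\in\E$. Hence $e^{-V}=q^2$, where
$q=e^{-(V-V_\delta)/2}\tanh\frac{\pi x}{4\delta}$ is odd and holomorphic in a strip,
has only one zero there, and tends to $\pm1$ exponentially.
The zero is at the origin and is simple.
The partition function takes the form
\begin{equation}
Z(N)=\frac{\kappa^N}{N!}\int d^Nx\,\Psi^2,\quad
\Psi=\prod_ie^{-U(x_i)/2}\prod_{i<j}q(x_{ij}),\quad
\kappa=\frac{q'(0)}{2\pi}.
\label{gas}
\end{equation}
Indeed, the factors with $i=j$ in (\ref{Zdef}) give $\kappa=\prod_Is_b(\frac{iQ}2-ia_I)$,
and $e^{-V(x)}\sim4\pi^2\kappa^2x^2$ for small $x$.

\subsection{General formula}
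Let us define
\begin{equation}
V_0=\int V\,dx,\quad V_2=\int x^2V\,dx,\quad \ell=\frac1{c_+}+\frac1{c_-}.
\end{equation}
The statement proved in the next two sections is this:
\emph{for any $K$ and $U$ satisfying (A) and (B), the integral (\ref{gas})
has the form (\ref{airy}) with a real constant $A$ and}
\begin{equation}
C=\frac{\ell}{2V_0},\quad
B=-\frac1{V_0}\int(U-U_0)dx+\frac{(c_++c_-)V_2}{4V_0^2}
-\frac{\ell}{2\pi}\int_0^\infty\log K(t)\,dt .
\label{general}
\end{equation}

Let us evaluate this for the gauge theory. From (\ref{Kdef}) we obtain
\begin{align}
&V_0=2\pi a_1a_2a_3,\quad
V_2=\frac{V_0}{12}\Big(b^2+b^{-2}-\sum_Ia_I^2\Big),\nonumber\\
&\int_0^\infty\log K\,dt=-\frac{\pi^2}6\Big(\sum_I\frac1{a_I}-Q\Big).
\end{align}
The Fourier transform of $-\log D_y(x)-2\pi y|x|$ is
$4\pi y/t^2-\pi\sinh yt/(tS(t))$. Its value at $t=0$ and the shifts by $m_f$ give
\begin{equation}
\int(U-U_0)dx=\sum_f\left[\frac{\pi\nu_f}6(b^2+b^{-2}-4\nu_f^2)+2\pi\nu_fm_f^2\right].
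\end{equation}
Substituting these into (\ref{general}), we obtain (\ref{BC}).

\section{Loop equations}\label{loop.sec}
In this section $N$ is fixed, and $\langle\cdots\rangle$ is the normalized average
with the weight $\Psi^2$. We write $Vf$ for the convolution of $V$ and $f$.
By (A), both $V$ and $V^{-1}$ act on $\E$.

\subsection{Mean density}
We define the eigenvalue density and the potential felt by a probe,
\begin{equation}
\rho(x)=\sum_{j=1}^N\delta(x-x_j),\quad \phi=U+V\rho .
\end{equation}
Their leading approximations are
\begin{equation}
\rho_0=\frac{(\mu-U)_+}{V_0},\quad \phi_0=U+V\rho_0,
\end{equation}
where $\mu$ is fixed by $\int\rho_0dx=N$. This gives $N=C\mu^2+{\cal O}(1)$.
The function $\rho_0$ is Lipschitz uniformly in $N$, and so
$\phi_0=\mu+(U-\mu)_++{\cal O}(1)$.

We need one a priori bound. If $g\in\E$ satisfies
\begin{equation}
|\wh g(t)|\le Me^{-\alpha|t|},
\label{class}
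\end{equation}
then
\begin{equation}
\big\langle|e^{(g,\rho)}|\big\rangle\le|e^{(g,\rho_0)}|\,e^{o(\mu)},
\label{apriori}
\end{equation}
uniformly in $g$ for fixed $M$ and $\alpha$. This is proved in Appendix \ref{bound.sec}.
Note that (\ref{class}) is invariant under real translations of $g$.

\subsection{Linear loop equation}
Let $h\in\E$ be a complex source satisfying (\ref{class}), and put
$\langle X\rangle_h=\langle Xe^{-(h,\phi)}\rangle$.
Up to the factor $e^{-(h,U)}$, the source replaces $U$ by $U_h=U+Vh$.
We denote the corresponding $\Psi$ by $\Psi_h$, and define
\begin{equation}
\Pi(z)=e^{-U_h(z)/2}\prod_{j=1}^Nq(z-x_j).
\end{equation}
For $f\in\E_\alpha$ and a small fixed $\eta>0$ we consider
\begin{equation}
I_\pm(\epsilon)=\int_{{\bf R}\pm i\eta}dz\,f(z)
\left\langle\frac{\Pi(z+\epsilon/2)}{\Pi(z-\epsilon/2)}\right\rangle_h .
\end{equation}
These functions are holomorphic in $|\epsilon|<2\eta$.

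For a given configuration, the difference of the two contours picks up the
poles at $z=x_i+\epsilon/2$. The residues of the ratio are
\begin{equation}
\frac{\Pi(x_i+\epsilon)}{\Pi'(x_i)}
=\frac{q(\epsilon)}{q'(0)}\frac{\Psi_h(\ldots,x_i+\epsilon,\ldots)}{\Psi_h(\ldots,x_i,\ldots)} .
\end{equation}
We take the average, and shift the contour of $x_i$ by $-\epsilon/2$.
The $N$ poles contribute equally, and we obtain the exact identity
\begin{equation}
I_-(\epsilon)-I_+(\epsilon)=\frac{iNq(\epsilon)e^{-(h,U)}}{\kappa\int d^Nx\,\Psi^2}
\int d^Nx\,f(x_1)\Psi_h(x_1+\tfrac\epsilon2,x_2,\ldots)\Psi_h(x_1-\tfrac\epsilon2,x_2,\ldots).
\label{exact}
\end{equation}
The right hand side is odd in $\epsilon$. This is equivalent to the statement that
\begin{equation}
H(\epsilon)=I_+(\epsilon)-I_-(-\epsilon)
\end{equation}
is an odd function.

Next we estimate $H$ for $|\epsilon|\le\eta$. On the line $\im z=\pm\eta$ we have
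\begin{equation}
\frac{\Pi(z+\epsilon/2)}{\Pi(z-\epsilon/2)}=e^{(g,\rho)+{\cal O}(1)},\quad
g(y)=\int_{-\epsilon/2}^{\epsilon/2}\frac{q'}{q}(z+w-y)\,dw .
\end{equation}
Up to a translation by $\re z$, the functions $g$ form a bounded subset of $\E_{\eta/4}$,
and so they satisfy (\ref{class}) uniformly.
Along a line above (below) the real axis, $\log q$ changes by $-i\pi$ ($+i\pi$).
Hence $\int g\,dy=\mp i\pi\epsilon$, and by the Lipschitz property of $\rho_0$,
\begin{equation}
\re(g,\rho_0)=\pm\pi\rho_0(\re z)\im\epsilon+{\cal O}(1).
\end{equation}
We apply (\ref{apriori}) to $g-Vh$.
At each point of the contour, either $\rho_0(\re z)\ge\gamma\mu$ or $|\re z|\ge\gamma\mu$,
and in the second case $f$ is exponentially small. It follows that
\begin{equation}
|I_\pm(\pm\epsilon)|\le\|f\|_\alpha|e^{-(h,\phi_0)}|\,e^{-\gamma\mu|\im\epsilon|+o(\mu)}
\quad\mbox{for}\quad\im\epsilon\le0 .
\label{Ibound}
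\end{equation}
Thus $H$ obeys this bound on the lower half of the disk.
Because $H$ is odd, it obeys the same bound on the upper half.
The function $\log|H(\epsilon)/\epsilon|$ is subharmonic, so its value at $\epsilon=0$ is
at most its average over the circle $|\epsilon|=\eta$. On this circle
$|\im\epsilon|$ has the positive average $2\eta/\pi$.
Therefore $H'(0)$ is exponentially small.

On the other hand, the sum of the two contours is twice the principal value, and
$2\Pi'/\Pi=-U_h'-\sum_jV'(z-x_j)$. Integrating by parts, we find
\begin{equation}
H'(0)=\sum_\pm\int_{{\bf R}\pm i\eta}dz\,f(z)\Big\langle\frac{\Pi'(z)}{\Pi(z)}\Big\rangle_h
=\langle(f',\phi+Vh)\rangle_h .
\end{equation}
We have obtained a loop equation which is linear in $\rho$:
\begin{equation}
\left|\langle(f',\phi+Vh)\rangle_h\right|\le M\|f\|_\alpha|e^{-(h,\phi_0)}|\,e^{-\gamma\mu}.
\label{linear}
\end{equation}

\subsection{Gaussian fluctuations}
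Let us define
\begin{equation}
{\cal G}[h]=e^{-\frac12(h,Vh)}\langle e^{-(h,\phi)}\rangle,\quad
G_N(s)={\cal G}[s\chi],\quad \chi(x)=\frac{e^{-x^2}}{\sqrt\pi}.
\end{equation}
$G_N$ is an entire function with $G_N(0)=1$.
The variation of ${\cal G}$ under $\delta h=f'$ is
$-e^{-\frac12(h,Vh)}\langle(f',\phi+Vh)\rangle_h$.
So (\ref{linear}) says that ${\cal G}[h]$ depends only on the total charge of $h$,
up to a small error.

To make this precise, let $h$ range over a bounded subset of $\E_\alpha$,
and put $s=\int h\,dx$ and $h_x(y)=h(y-x)$ for real $x$.
Then $(h_x,\phi_0)=\mu s+{\cal O}(1+|x|)$.
We connect $s\chi$ to $h$ by a straight line, along which $f$ is the
primitive of $h-s\chi$. We then connect $h$ to $h_x$ by translations,
along which $f$ is a translate of $-h$ with $\|f\|_\alpha\le Me^{\alpha|x|}$.
Integrating (\ref{linear}) along this path, we obtain
\begin{equation}
\langle e^{-(h_x,\phi)}\rangle
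=e^{\frac12(h,Vh)}\left[G_N(s)+{\cal O}\big(e^{M|x|-\gamma\mu-\mu\re s}\big)\right].
\label{gauss}
\end{equation}
From (\ref{apriori}) and Cauchy's estimate on circles of radius $1/\mu$ we also have, for bounded $s$,
\begin{equation}
|G_N(s)|+|G_N'(s)|\le e^{-\mu\re s+o(\mu)}.
\label{Gbound}
\end{equation}

We will need the one- and two-point functions of $\rho$ in the presence of
the source $h=s\chi$ with bounded real $s$.
We use $(g,\rho)=(V^{-1}g,\phi-U)$, apply (\ref{gauss}) to
$h+\tau_1V^{-1}g_1+\tau_2V^{-1}g_2$, and differentiate by
Cauchy's formula on $|\tau_i|=1/\mu$. The result is
\begin{align}
e^{-\frac12(h,Vh)}\langle(g_1,\rho)\rangle_h&\simeq(g_1,\sigma-h)\,G_N(s),\nonumber\\
e^{-\frac12(h,Vh)}\langle(g_1,\rho)(g_2,\rho)\rangle_h
&\simeq\left[(g_1,\sigma-h)(g_2,\sigma-h)+(g_1,V^{-1}g_2)\right]G_N(s).
\label{moments}
\end{align}
The errors are ${\cal O}(e^{-\gamma\mu-\mu s})$ times $\|g_1\|_\alpha$ and
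$\|g_1\|_\alpha\|g_2\|_\alpha$, respectively. We defined
\begin{equation}
\sigma=V^{-1}(\lambda-U),\quad \lambda=-\frac{d}{ds},
\end{equation}
where $\lambda$ acts only on $G_N$ and can be treated as a number until the end.
Because $U''\in\E$ and $1/\wh V=1/V_0+V_2t^2/(2V_0^2)+{\cal O}(t^4)$,
the function $\sigma$ is of the form
\begin{equation}
\sigma=\frac{\lambda-U}{V_0}+\sigma_1,\quad \sigma_1\in\E,\quad
\int\sigma_1dx=\frac{(c_++c_-)V_2}{2V_0^2}.
\label{sigma}
\end{equation}

\subsection{Airy equation}
To determine $G_N$ we use the vector field
\begin{equation}
\xi(x)=\frac{1+\tanh x}{2c_+}-\frac{1-\tanh x}{2c_-},
\end{equation}
which is chosen so that $\xi U'-1\in\E$.
The identity $\int d^Nx\sum_i\partial_i(\xi(x_i)\Psi_h^2)=0$ reads
\begin{equation}
\Big\langle N+(\xi U_h'-1,\rho)+\frac12(\rho,T\rho)\Big\rangle_h=0,\quad
T(x,y)=(\xi(x)-\xi(y))V'(x-y).
\label{virial}
\end{equation}
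The term $\sum_i\xi'(x_i)$ has been absorbed into the diagonal part $T(x,x)=-2\xi'(x)$.

The kernel $T$ is holomorphic in a product of strips and decays exponentially
in both variables. For small $\alpha$, the Fourier transform of
$T(x,y)\cosh\alpha x\cosh\alpha y$ is therefore ${\cal O}(e^{-2\alpha(|t|+|t'|)})$.
This represents $T$ as a superposition of products of the functions
$e^{itx}/\cosh\alpha x$, whose norms in $\E_\alpha$ are ${\cal O}(e^{\alpha|t|})$.
Hence we can apply (\ref{moments}) to (\ref{virial}), and the errors are integrable
over $t$ and $t'$. We obtain
\begin{equation}
\Big[N+(\xi U_h'-1,\sigma-h)+\frac12(\sigma-h,T(\sigma-h))+\frac12\tr(TV^{-1})\Big]G_N(s)
={\cal O}(e^{-\gamma\mu-\mu s}).
\label{ode0}
\end{equation}
Let us evaluate the bracket in three steps.

First, we collect the terms containing $h$. Since $(V\sigma)'=-U'$, we have
\begin{equation}
(\sigma,Th)=(\xi\sigma,(Vh)')-(\xi h,U'),\quad \frac12(h,Th)=(\xi h,(Vh)').
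\end{equation}
With these relations all the $h$-dependent terms cancel except $(1,h)=s$.

Second, we compute the trace. We have $\int T(y+u,y)dy=\ell uV'(u)$,
whose Fourier transform is $-2\pi\ell K'(t)$. Therefore
\begin{equation}
\frac12\tr(TV^{-1})=-\frac{\ell}{4\pi}\int_{-\infty}^\infty\frac{tK'}{K}dt
=\frac{\ell}{2\pi}\int_0^\infty\log K\,dt .
\label{trace}
\end{equation}

Third, we compute $P=-(\xi U'-1,\sigma)-\frac12(\sigma,T\sigma)$.
These integrals converge absolutely, so we may restrict them to $J=[-R,R]$ and
send $R\to\infty$. Using $(V\sigma)'=-U'$ again, we find
\begin{equation}
P=\lim_{R\to\infty}\left[\int_J\sigma\,dx
+\int_Jdx\int_{{\bf R}\setminus J}dy\,\xi(x)\sigma(x)V'(x-y)\sigma(y)\right].
\end{equation}
The double integral comes from the neighborhoods of $\pm R$, where $\xi$ is constant and
$\sigma$ is linear up to exponentially small terms. With $u=|x-y|$, the two ends contribute
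\begin{equation}
-\frac1{c_\pm}\int_0^\infty du\,V'(u)\left[\sigma(\pm R)^2u-\frac{c_\pm^2}{V_0^2}\frac{u^3}6\right]
=\frac{(\lambda-c_\pm R)^2}{2c_\pm V_0}-\frac{c_\pm V_2}{4V_0^2}.
\end{equation}
We add $\int_J\sigma\,dx$, computed from (\ref{sigma}). The dependence on $R$ cancels, and
\begin{equation}
P=\frac{\ell\lambda^2}{2V_0}-\frac1{V_0}\int(U-U_0)dx+\frac{(c_++c_-)V_2}{4V_0^2}.
\label{Pval}
\end{equation}

By (\ref{trace}) and (\ref{Pval}), the bracket in (\ref{ode0}) is $N+s-C\lambda^2-B$,
with $B$ and $C$ given by (\ref{general}). This is the Airy equation
\begin{equation}
CG_N''(s)-(N+s-B)G_N(s)={\cal O}(e^{-\gamma\mu-\mu s}).
\label{ode}
\end{equation}

We still have to exclude the growing solution. Let
\begin{equation}
{\cal A}(n)=\Ai\!\left[C^{-1/3}(n-B)\right],\quad Y(s)=\frac{{\cal A}(N+s)}{{\cal A}(N)}.
\end{equation}
For bounded $s$ we have $Y=e^{-\mu s}(1+o(1))$ and $Y'={\cal O}(\mu Y)$.
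By (\ref{ode}), the Wronskian ${\cal W}=G_N'Y-G_NY'$ satisfies
${\cal W}'={\cal O}(e^{-\gamma\mu-2\mu s})$.
For any fixed $s_1$, (\ref{Gbound}) gives $|{\cal W}(s_1)|\le e^{-2\mu s_1+o(\mu)}$.
Integrating downward from $s_1$, we find
$(G_N/Y)'={\cal W}/Y^2={\cal O}(e^{-\gamma\mu})$ for bounded $s\le s_1-1$.
Since $G_N(0)=Y(0)=1$, we conclude that on any bounded real interval
\begin{equation}
G_N(s)=\frac{{\cal A}(N+s)}{{\cal A}(N)}\left(1+{\cal O}(e^{-\gamma\mu})\right).
\label{Gsol}
\end{equation}

\section{$N$ to $N+1$}\label{step.sec}
According to (\ref{Gsol}), a source of charge $s$ acts like $s$ extra eigenvalues.
In this section we show that this is also true for the normalization of $Z(N)$.

We apply (\ref{exact}) to $N+1$ eigenvalues with $h=0$, $f(x)=e^{-x^2}$,
$\epsilon=2i\tau$ and $\eta=2\tau$, where $\tau>0$ is small and fixed.
Using $\Psi_{N+1}(z,x_1,\ldots,x_N)=\Pi(z)\Psi_N$ and $q(2i\tau)=i|q(2i\tau)|$, we obtain
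\begin{equation}
\big[I_+(2i\tau)-I_-(2i\tau)\big]_{N+1}
=|q(2i\tau)|\frac{Z(N)}{Z(N+1)}\int dx\,f(x)\big\langle\Pi(x+i\tau)\Pi(x-i\tau)\big\rangle_N .
\label{step}
\end{equation}
The observables on both sides are exponentials of linear functionals of $\phi$,
and we can evaluate them by (\ref{gauss}).

Because $V'$ has a pole with residue $-2$ at the origin, the Fourier transform of
$V'(x\pm iy)$ for small $y>0$ is $2\pi i(K(t)\pm1)e^{\mp yt}$.
From this we find
\begin{align}
-\log\left[q(x+i\tau)q(x-i\tau)\right]&=Vh_1,&
\wh h_1&=\cosh\tau t-\frac{\sinh\tau t}{K(t)},\nonumber\\
-\log\frac{q(x+3i\tau)}{q(x+i\tau)}&=Vh_2,&
\wh h_2&=-\Big(1+\frac1{K(t)}\Big)e^{-2\tau t}\sinh\tau t .
\label{h12}
\end{align}
For small $\tau$, both $h_1$ and $h_2$ are in $\E$ by (A). Their charges are
\begin{equation}
\wh h_1(0)=1+s_0,\quad \wh h_2(0)=s_0,\quad s_0=-\frac{2\pi\tau}{V_0}<0 .
\end{equation}
Let $\Lambda$ be the function obtained by applying the Fourier multiplier
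$-\sinh\tau t/K(t)$ to $U$. It is real on the real axis, and for small $\tau$
it is holomorphic with linear growth in $|\im x|\le2\tau$.
A shift of $x$ by $iy$ is the multiplier $e^{-yt}$.
Substituting $V\rho=\phi-U$ and collecting the terms containing $U$, we obtain
\begin{align}
\Pi(x+i\tau)\Pi(x-i\tau)&=\exp\left[\Lambda(x)-(h_1*\phi)(x)\right],\nonumber\\
\frac{\Pi(x+3i\tau)}{\Pi(x+i\tau)}&=\exp\left[\Lambda(x+2i\tau)-(h_2*\phi)(x)\right].
\end{align}

Now we use (\ref{gauss}). The factor $e^{M|x|}$ in the error is integrable against $f$,
and $G_N(s)$ is of order $e^{-\mu s}$ by (\ref{Gsol}).
After shifting the contour in $I_+$ back to the real axis, we have
\begin{align}
\int dx\,f\big\langle\Pi(x+i\tau)\Pi(x-i\tau)\big\rangle_N
&=e^{\frac12(h_1,Vh_1)}\,(f,e^\Lambda)\,G_N(1+s_0)\left(1+{\cal O}(e^{-\gamma\mu})\right),\nonumber\\
I_+(2i\tau)&=e^{\frac12(h_2,Vh_2)}\,(f,e^\Lambda)\,G_{N+1}(s_0)\left(1+{\cal O}(e^{-\gamma\mu})\right),
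\end{align}
where $(f,e^\Lambda)>0$. In particular $I_+(2i\tau)$ is of order $e^{\mu|s_0|}$.
By (\ref{Ibound}), $|I_-(2i\tau)|\le e^{o(\mu)}$, and this term can be absorbed into the error.

The two Gaussian factors are related by
\begin{align}
(h_1,Vh_1)-(h_2,Vh_2)
&=\int dt\,\frac{K}{t}\left[\wh h_1(t)\wh h_1(-t)-\wh h_2(t)\wh h_2(-t)\right]\nonumber\\
&=\int\frac{dt}{t}\left[K\cosh2\tau t-\sinh2\tau t\right]
=-2\log|q(2i\tau)| .
\end{align}
The last equality is the first line of (\ref{h12}) at $x=0$, with $\tau$ replaced by $2\tau$.
This exactly cancels the factor $|q(2i\tau)|$ in (\ref{step}), and we are left with
\begin{equation}
Z(N+1)G_{N+1}(s_0)=Z(N)G_N(1+s_0)\left(1+{\cal O}(e^{-\gamma\mu})\right).
\end{equation}
Substituting (\ref{Gsol}), we obtain
\begin{equation}
\frac{Z(N+1)}{{\cal A}(N+1)}=\frac{Z(N)}{{\cal A}(N)}\left(1+{\cal O}(e^{-\gamma\sqrt N})\right).
\label{recursion}
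\end{equation}
The errors are summable over $N$, and the tail of the sum is again exponentially small in $\sqrt N$.
Hence $Z(N)/{\cal A}(N)$ converges at this rate to a positive limit, which we call $e^AC^{-1/3}$.
This completes the proof of (\ref{airy}) and (\ref{general}).

\section{Large $N$ expansion}\label{largen.sec}
\subsection{Free energy}
The asymptotic series of the Airy function gives the free energy to all orders. It begins with
\begin{equation}
F=\frac{2(N-B)^{3/2}}{3\sqrt C}+\frac14\log\left[16\pi^2C(N-B)\right]-A+{\cal O}(N^{-3/2}).
\end{equation}
Let us vary $v$ while keeping the R charges, $v\zeta$ and $vm_f$ fixed.
With $n=\sum_f(1-\Delta_f)$, (\ref{BC}) gives
\begin{align}
&C=v^4C_{\rm round},\quad B=B_{\rm round}+(v^2-1)B_1,\nonumber\\
&B_1=\frac n{12}\left(\frac1{\Delta_1\Delta_2\Delta_3}+\frac{\sum_I\Delta_I^{-1}}{n^2-v^2\zeta^2}\right).
\end{align}
Thus the squashing affects the $N$ dependence only by rescaling $C$ and shifting $N$.
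The first relation reproduces (\ref{leading}). Because $B_1>0$, that relation always
fails at the next order when $v\neq1$:
\begin{equation}
F_{\rm squashed}-\frac1{v^2}F_{\rm round}
=-\Big(1-\frac1{v^2}\Big)\frac{B_1}{\sqrt{C_{\rm round}}}N^{1/2}+{\cal O}(\log N).
\end{equation}

\subsection{Examples}
The ADHM theory has $N_f$ flavors with $\Delta_f=1-\Delta_3/2$.
We set $m_f=0$ and define $\Delta_\pm=\Delta_3/2\pm v\zeta/N_f$. Then
\begin{align}
C&=\frac{v^4}{8\pi^2N_f\Delta_1\Delta_2\Delta_+\Delta_-},\nonumber\\
B&=\frac{N_f}{24}\left[1-\frac2{\Delta_1}-\frac2{\Delta_2}+\frac{v^2}{\Delta_1\Delta_2}\right]\nonumber\\
&\quad+\frac1{24N_f}\left[\Big(\frac1{\Delta_+}+\frac1{\Delta_-}\Big)
\Big(\frac{v^2}{\Delta_1}+\frac{v^2}{\Delta_2}-2\Big)+\frac{v^2}{\Delta_+\Delta_-}\right].
\end{align}
At the superconformal point all four charges are $1/2$.
For $v=1$ we recover $C=2/(\pi^2N_f)$ and $B=1/(2N_f)-N_f/8$ of \cite{MezeiPufu,GM},
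and for $b^2=3$ and $N_f=1$ we recover $C=9/(8\pi^2)$ and $B=1/8$ of \cite{Hatsuda}.
For $N_f=1$ the coefficients are symmetric under all permutations of
$(\Delta_1,\Delta_2,\Delta_+,\Delta_-)$, although this symmetry is not manifest in (\ref{Zdef}).
They agree for all parameters with the coefficients conjectured for the ABJM theory
at level one, which are given in (3.3) of \cite{BGGPS2}.

The $V^{5,2}$ theory at the superconformal point has $\Delta_I=2/3$, $\zeta=0$, and
$N_f$ massless flavors with $\Delta_f=1/3$. We obtain
\begin{equation}
C=\frac{81v^4}{64\pi^2N_f},\quad
B=-\frac{N_f}6-\frac1{4N_f}+\frac{3v^2}{16}\Big(N_f+\frac3{N_f}\Big).
\end{equation}
For $v=1$ this gives $B=(N_f^2+15)/(48N_f)$, and proves the conjecture (5.10) of \cite{GH}.

\subsection{Constant term}
Let us change $U$ by a real function $g\in\E$. The partition function is multiplied by
$\langle e^{-(g,\rho)}\rangle$, which is given by (\ref{gauss}) with $h=V^{-1}g$.
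By (\ref{Gsol}), the factor $G_N(s)$ accounts for the change $B\to B-s$. The remaining factor gives
\begin{equation}
A[U+g]-A[U]=(g,V^{-1}U)+\frac12(g,V^{-1}g).
\label{deltaA}
\end{equation}
This applies to any two sets of flavors with the same $\nu$.
The Fourier transform of the flavor part of (\ref{Udef}) is
$-\pi\sum_fe^{-im_ft}\sinh\nu_ft/(tS(t))$, taken as a Hadamard finite part (f.p.) at $t=0$.
The linear part of $U$ contributes $2\pi\zeta V_0^{-1}\int xg\,dx$ to (\ref{deltaA}). Therefore
\begin{equation}
A=\frac18\fp\!\int_0^\infty\frac{dt}t\,
\frac{\big|\sum_fe^{im_ft}\sinh\nu_ft\big|^2}{S(t)\prod_I\sinh\frac{a_It}2}
+\frac{2\pi\zeta\sum_f\nu_fm_f(m_f^2-\nu_f^2)}{3a_1a_2a_3}+A_0,
\label{Aform}
\end{equation}
where $A_0$ depends only on $b$, $a_I$, $\nu$ and $\zeta$.
This fixes the complete dependence of $A$ on the flavor masses.
It also relates different theories. For example, the $V^{5,2}$ theory with $N_f$ flavors and
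the ADHM theory with $2N_f$ flavors, $\Delta_I=2/3$ and $\zeta=0$ have the same $\nu$, and
\begin{equation}
A_{V^{5,2}}-A_{\rm ADHM}=N_f^2\log s_b(iQ/6).
\end{equation}

We have not computed $A_0$. For the ADHM theory with one flavor, the
proposal of \cite{BGGPS2} for the dual ABJM theory is equivalent to
\begin{equation}
A_0\stackrel{?}{=}\fp\!\int_0^\infty\frac{dt}t\,
\frac{\sinh bt+\sinh\frac tb-\sum_I\sinh a_It}{32\,S(t)\prod_I\sinh\frac{a_It}2}
\sum_\pm\coth\frac{(\nu\pm\zeta)t}2 .
\label{A0}
\end{equation}

\subsection{Derivatives with respect to the parameters}
Integrated correlators are derivatives of $F$ with respect to the parameters.
The logarithm of (\ref{airy}) can be differentiated any number of times,
with an error of the same type.

To show this, let $R_N$ be the logarithm of the error factor in (\ref{recursion}).
All our estimates are locally uniform in $Q$, $\Delta_I$, $\Delta_f$, $m_f$ and $\zeta$.
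The derivatives of $U$ with respect to these parameters are ${\cal O}(1+|x|)$,
and those of $V$ are bounded. The boundedness of $q$ and the lower bound (\ref{lower}) give
$\langle e^{\gamma\sum_i|x_i|}\rangle\le e^{MN^2}$, so each moment of $\sum_i|x_i|$ grows at most polynomially in $N$.
The same then holds for each derivative of $\log Z$ and of $R_N$.
By the interpolation inequality $\|R_N\|_{C^k}^2\le M\|R_N\|_{C^0}\|R_N\|_{C^{2k}}$
on a small ball in the parameter space, each derivative of $R_N$ is exponentially small in $\sqrt N$.
Summing over $N$, we see that $A$ is smooth and obtain the claim.

Since (\ref{Zdef}) is holomorphic in the parameters, this includes derivatives with respect
to real masses of the adjoint fields and a real FI parameter, evaluated where these vanish.

\section{Conclusions}\label{conc.sec}
We proved that the squashed sphere partition function of $U(N)$ theories with
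three adjoint fields and fundamental flavors is an Airy function up to exponentially
small corrections. The result holds for both kinds of squashing and for general R charges.
The coefficients $B$ and $C$ are given by (\ref{BC}), and they confirm the values conjectured
for the ADHM and $V^{5,2}$ theories in the cases compared in Section \ref{largen.sec}.
The Airy form follows from the conditions (A) and (B) alone,
and needs neither free fermions nor special identities of the double sine function.

Three problems remain. The first is the constant $A_0$, which depends on the
ends of the gas; we have not proved (\ref{A0}).
The second is the size of the non-perturbative corrections, for which we obtain only
some exponent $\gamma>0$.
The third is the extension to complex integrands, which appear for Chern-Simons quivers
and for finite real adjoint masses or FI parameters.
In particular, our result applies to the ABJM theory only at level one, and only through the duality
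with the ADHM theory. The identities (\ref{exact}) and (\ref{virial}) do not rely on positivity,
but the bound (\ref{apriori}) does, and a substitute for it would be needed.

\appendix
\section{Upper and lower bounds for the partition function}\label{bound.sec}
Here we prove (\ref{apriori}). Replacing $g$ by its real part on the real axis,
we may assume that $g$ is real. Let
\begin{equation}
F_0=\mu N-\frac{V_0}2\int\rho_0^2\,dx .
\end{equation}
We will show that for all $L>0$
\begin{align}
\log\left[Z(N)\langle e^{L(g,\rho)}\rangle\right]&\le-F_0+L(g,\rho_0)+ML^2+M\mu^{3/2},
\label{upper}\\
\log Z(N)&\ge-F_0-M\mu^{3/2}\log\mu .
\label{lower}
\end{align}
We then choose $L=\mu^{3/4}$ and use
$\langle e^{(g,\rho)}\rangle\le\langle e^{L(g,\rho)}\rangle^{1/L}$.
This gives (\ref{apriori}) with $o(\mu)={\cal O}(\mu^{3/4}\log\mu)$.

We set $\delta=\mu^{-1/2}$ and $W=V-V_\delta$, where $V_\delta$ is given by (\ref{Vdelta}).
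On a fixed bounded interval, $K/t$ has a positive minimum while $\tanh(\delta t)/t\le\delta$.
For large $t$, $K-1$ decays at a fixed exponential rate while $1-\tanh\delta t\ge e^{-2\delta t}$. Hence
\begin{equation}
\wh W(t)\ge\frac{\gamma e^{-2\delta|t|}}{1+|t|},\quad \wh W(0)=V_0-2\pi\delta .
\label{Wpos}
\end{equation}
The support of $\rho_0$ is an interval. Let $X$ be the set consisting of its two ends and the origin.
The second derivative $\rho_0''$ is $-U''/V_0$ on the support, plus delta functions of
bounded weight at the ends. $W$ is even, and $\int|W|e^{\gamma|x|}dx$ is bounded uniformly in $\delta$.
Taylor's formula therefore gives
\begin{equation}
\big|W\rho_0-\wh W(0)\rho_0\big|\le M\sum_{x_*\in X}e^{-\gamma|x-x_*|}.
\label{local}
\end{equation}
The same holds with $V$ in place of $W$.

\subsection{Upper bound}
Let $\kappa_\delta=1/(8\delta)$. Since $W(0)=2\log(\kappa_\delta/\kappa)$,
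the Cauchy determinant formula gives
\begin{equation}
\kappa^N\prod_{i<j}q(x_{ij})^2=e^{-\frac12(\rho,W\rho)}
\det_{i,j}\frac{\kappa_\delta}{\cosh\frac{\pi x_{ij}}{4\delta}} .
\end{equation}
The determinant is non-negative, and its entries are the kernel of the operator
$1/(2\cosh2\delta p)$, where $p=-i\,d/dx$.
By (\ref{class}) and (\ref{Wpos}), $\int|\wh g|^2/\wh W\,dt\le M$.
Completing the square in $\rho-\rho_0$, we have
\begin{equation}
-\frac12(\rho,W\rho)+L(g,\rho)\le-(\rho,W\rho_0)+\frac12(\rho_0,W\rho_0)+L(g,\rho_0)+ML^2 .
\end{equation}
By (\ref{local}), the resulting one-body potential satisfies $U+W\rho_0\ge\mu-\omega$, where
\begin{equation}
\omega(x)=\frac{2\pi\delta}{V_0}(\mu-U(x))+\sum_{x_*\in X}\frac{M}{\cosh\delta(x-x_*)} .
\end{equation}
The remaining $N$-fold integral is one term in the Fredholm expansion of $\det(1+\Theta)$,
where $\Theta=e^{\omega/2}(2\cosh2\delta p)^{-1}e^{\omega/2}$ is positive and of trace class.
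All the terms are non-negative. Thus the left hand side of (\ref{upper}) is at most
\begin{equation}
-\mu N+\frac12(\rho_0,W\rho_0)+L(g,\rho_0)+ML^2+\tr\log(1+\Theta).
\label{upper2}
\end{equation}

We estimate the trace by the Berezin-Lieb method\cite{Berezin,Lieb}.
The coherent states $\psi(x)=\pi^{-1/4}e^{ikx-(x-y)^2/2}$ resolve the identity with
the measure $dy\,dk/2\pi$, and the concavity of the logarithm gives
\begin{equation}
\tr\log(1+\Theta)\le\int\frac{dy\,dk}{2\pi}\log\left(1+\langle\psi|\Theta|\psi\rangle\right).
\end{equation}
We have $(2\cosh2\delta p)^{-1}\le e^{\mp2\delta p}$, and $|\omega'|\le M\delta$ in a fixed strip.
Choosing the sign according to that of $k$, we find
\begin{equation}
\langle\psi|\Theta|\psi\rangle\le\int dx\,\big|(e^{\omega/2}\psi)(x\pm i\delta)\big|^2
\le e^{\omega(y)-2\delta|k|+M\delta}.
\end{equation}
We integrate over $k$ with the help of $\log(1+e^u)\le u_++e^{-|u|}$.
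The region where $\omega+M\delta>0$ has length ${\cal O}(\mu)$, and far from it $\omega$
decreases linearly with a slope of order $\delta$. Therefore
\begin{align}
\tr\log(1+\Theta)&\le\frac1{4\pi\delta}\int(\omega+M\delta)_+^2\,dy+{\cal O}(\mu/\delta)\nonumber\\
&\le\pi\delta\int\rho_0^2\,dy+{\cal O}(\mu/\delta+\delta\mu^2+\delta^{-2}).
\end{align}
The error is ${\cal O}(\mu^{3/2})$. By (\ref{local}),
$\frac12(\rho_0,W\rho_0)=(\frac12V_0-\pi\delta)\int\rho_0^2\,dx+{\cal O}(\mu)$.
Substituting these into (\ref{upper2}), we obtain (\ref{upper}).

\subsection{Lower bound}
The coordinate $y=\int_{-\infty}^x\rho_0$ maps the support of $\rho_0$ onto $[0,N]$.
As a trial distribution we take the circular unitary ensemble in this coordinate,
\begin{equation}
\frac1{N!\,N^N}\prod_{i<j}\Big(2\sin\frac{\pi(y_i-y_j)}N\Big)^2\prod_i\rho_0(x_i)dx_i .
\end{equation}
This is normalized. Its one- and two-point functions in $y$ are $1$ and $1-\Sigma(y-y')^2$,
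where $\Sigma(u)=\sin\pi u/(N\sin\frac{\pi u}N)$ and $\int_0^N\Sigma^2du=1$\cite{Mehta}.
Jensen's inequality and $\int_0^N\log|2\sin\frac{\pi u}N|\,du=0$ give
\begin{align}
\log Z(N)&\ge-(U,\rho_0)-\frac12(\rho_0,V\rho_0)+\int_0^N\!\!\int_0^Ndy\,dy'\,\Sigma(y-y')^2\log r,\nonumber\\
r&=\frac{2\kappa N\,|\sin\frac{\pi(y-y')}N|}{\rho_0(x)\,|q(x-x')|}.
\label{jensen}
\end{align}
By (\ref{local}) for $V$, the first two terms are $-F_0+{\cal O}(\mu)$.

Let $d$ be the distance between $y$ and $y'$ on the circle of length $N$, so that
$\Sigma^2\le\min(1,d^{-2})$. We divide the integral into two regions.
If $\rho_0(x)\ge\mu^{3/4}$ and $d\le\mu^{1/2}$, then $|x-x'|={\cal O}(\mu^{-1/4})$.
Because $q$ is odd and $q'(0)=2\pi\kappa$, we have $r=1+{\cal O}(\mu^{-1/2})$.
This region contributes ${\cal O}(N\mu^{-1/2})={\cal O}(\mu^{3/2})$.

The rest has total weight ${\cal O}(\mu^{3/2})$ with respect to $\Sigma^2dy\,dy'$.
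Indeed, the set of $y$ with $\rho_0(x)<\mu^{3/4}$ has length ${\cal O}(\mu^{3/2})$,
and the part with $d>\mu^{1/2}$ has weight ${\cal O}(N\mu^{-1/2})$.
There we use $r\ge d/(M\mu)$, which follows from $\rho_0\le M\mu$ and $|q|\le M$.
Since $\log d$ is integrable at $d=0$, this region contributes at least $-M\mu^{3/2}\log\mu$
to (\ref{jensen}). This proves (\ref{lower}).

\begin{thebibliography}{99}
\bibitem{KWY} A.~Kapustin, B.~Willett and I.~Yaakov,
``Exact Results for Wilson Loops in Superconformal Chern-Simons Theories with Matter,'' arXiv:0909.4559.
\bibitem{Jafferis} D.~L.~Jafferis,
``The Exact Superconformal R-Symmetry Extremizes Z,'' arXiv:1012.3210.
\bibitem{HHL1} N.~Hama, K.~Hosomichi and S.~Lee,
``Notes on SUSY Gauge Theories on Three-Sphere,'' arXiv:1012.3512.
\bibitem{HHL2} N.~Hama, K.~Hosomichi and S.~Lee,
``SUSY Gauge Theories on Squashed Three-Spheres,'' arXiv:1102.4716.
\bibitem{IY} Y.~Imamura and D.~Yokoyama,
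``${\cal N}=2$ supersymmetric theories on squashed three-sphere,'' arXiv:1109.4734.
\bibitem{MPS} D.~Martelli, A.~Passias and J.~Sparks,
``The gravity dual of supersymmetric gauge theories on a squashed three-sphere,'' arXiv:1110.6400.
\bibitem{Hristov} K.~Hristov,
``ABJM at finite $N$ via 4d supergravity,'' arXiv:2204.02992.
\bibitem{BHR1} N.~Bobev, J.~Hong and V.~Reys,
``Large $N$ Partition Functions of the ABJM Theory,'' arXiv:2210.09318.
\bibitem{BHR2} N.~Bobev, J.~Hong and V.~Reys,
``Large $N$ Partition Functions of 3d Holographic SCFTs,'' arXiv:2304.01734.
\bibitem{Tale} N.~Bobev, P.-J.~De Smet, J.~Hong, V.~Reys and X.~Zhang,
``An Airy Tale at Large $N$,'' arXiv:2502.04606.
\bibitem{ABJM} O.~Aharony, O.~Bergman, D.~L.~Jafferis and J.~Maldacena,
``${\cal N}=6$ superconformal Chern-Simons-matter theories, M2-branes and their gravity duals,'' arXiv:0806.1218.
\bibitem{FHM} H.~Fuji, S.~Hirano and S.~Moriyama,
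``Summing Up All Genus Free Energy of ABJM Matrix Model,'' arXiv:1106.4631.
\bibitem{MP} M.~Mari\~no and P.~Putrov,
``ABJM theory as a Fermi gas,'' arXiv:1110.4066.
\bibitem{MezeiPufu} M.~Mezei and S.~S.~Pufu,
``Three-sphere free energy for classical gauge groups,'' arXiv:1312.0920.
\bibitem{GM} A.~Grassi and M.~Mari\~no,
``M-theoretic matrix models,'' arXiv:1403.4276.
\bibitem{Nosaka} T.~Nosaka,
``Instanton effects in ABJM theory with general R-charge assignments,'' arXiv:1512.02862.
\bibitem{HKP} K.~Hristov, N.~Kubo and Y.~Pang,
``$S^3$ partition functions and Equivariant CY$_4$/CY$_3$ correspondence from Quantum curves,'' arXiv:2603.19159.
\bibitem{Hatsuda} Y.~Hatsuda,
``ABJM on ellipsoid and topological strings,'' arXiv:1601.02728.
\bibitem{CKS} S.~M.~Chester, R.~R.~Kalloor and A.~Sharon,
``Squashing, Mass, and 3d Sphere Free Energy,'' arXiv:2102.05643.
\bibitem{KNP} N.~Kubo, T.~Nosaka and Y.~Pang,
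``Exact large $N$ expansion of mass deformed ABJM theory on squashed sphere,'' arXiv:2411.07334.
\bibitem{GH} S.~Geukens and J.~Hong,
``Subleading analysis for $S^3$ partition functions of ${\cal N}=2$ holographic SCFTs,'' arXiv:2405.00845.
\bibitem{Hong} J.~Hong,
``Constants in Sequences of M2-brane Partition Functions,'' arXiv:2608.04204.
\bibitem{BGGPS1} P.~Benetti Genolini, F.~Gaar, J.~P.~Gauntlett, J.~Park and J.~Sparks,
``Airy functions from quantum M-theory,'' arXiv:2607.07255.
\bibitem{BGGPS2} P.~Benetti Genolini, F.~Gaar, J.~P.~Gauntlett, J.~Park and J.~Sparks,
``Localizing the M-Theory Path Integral,'' arXiv:2609.31829.
\bibitem{Jafferis2} D.~L.~Jafferis,
``Quantum corrections to ${\cal N}=2$ Chern-Simons theories with flavor and their AdS$_4$ duals,'' arXiv:0911.4324.
\bibitem{MP2} M.~Mari\~no and P.~Putrov,
``Interacting fermions and ${\cal N}=2$ Chern-Simons-matter theories,'' arXiv:1206.6346.
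\bibitem{Johansson} K.~Johansson,
``On fluctuations of eigenvalues of random Hermitian matrices,'' Duke Math.\ J.\ {\bf 91}, 151 (1998).
\bibitem{BGG} A.~Borodin, V.~Gorin and A.~Guionnet,
``Gaussian asymptotics of discrete $\beta$-ensembles,'' arXiv:1505.03760.
\bibitem{BO} A.~Borodin and A.~Okounkov,
``A Fredholm determinant formula for Toeplitz determinants,'' arXiv:math/9907165.
\bibitem{Haldane} F.~D.~M.~Haldane,
``Luttinger liquid theory of one-dimensional quantum fluids,'' J.\ Phys.\ C {\bf 14}, 2585 (1981).
\bibitem{Berezin} F.~A.~Berezin,
``Covariant and contravariant symbols of operators,'' Math.\ USSR Izv.\ {\bf 6}, 1117 (1972).
\bibitem{Lieb} E.~H.~Lieb,
``The classical limit of quantum spin systems,'' Commun.\ Math.\ Phys.\ {\bf 31}, 327 (1973).
\bibitem{Mehta} M.~L.~Mehta, {\it Random Matrices}, 3rd edition, Elsevier (2004).
\end{thebibliography}
\end{document}
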